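\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{auxlemma}{Lemma}
\renewcommand{\theauxlemma}{0.\arabic{auxlemma}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}

\begin{document}

\title{Balancing and Smoothed Complexity for Tensor Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
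\maketitle

\begin{abstract}
We study the smoothed complexity of deciding whether two tensors differ by an invertible change of basis along every mode. It is shown that once an arbitrary $n\times\cdots\times n$ tensor of fixed order has been perturbed by complex noise of size $\sigma$, with probability $1-\delta$ its isomorphism with every other tensor can be decided exactly, in time polynomial in the input length, $\log(1/\sigma)$ and $\log(1/\delta)$. The same guarantee holds for the equivalence of homogeneous polynomials and for orbit closure intersection. This answers questions of Chizewer, Everett, Mithal and Qiao \cite{CEMQ}, whose smoothed analysis is confined to compact groups and to large noise. Our algorithm balances the partial traces of both tensors and then solves a linear system. It is analyzed by means of a dimension-free Remez inequality on the set of balanced tensors and a system of covariants of polynomial degree. These covariants also show that high-precision tensor scaling takes polynomial time outside of a hypersurface of polynomial degree.

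\smallskip
\noindent\textit{Keywords:} Kempf--Ness theorem; orbit closure intersection; partial trace; polynomial equivalence; Remez inequality; smoothed analysis; tensor isomorphism.
\end{abstract}

\section{Introduction}

A complex tensor of order $k$ and side length $n$ is an element $Y$ of $\cT=(\CC^n)^{\otimes k}$, with one index for each of its $k$ modes. Choosing a new basis for every mode replaces $Y$ by
\begin{align*}
[gY]_{i_1\ldots i_k}=\sum_{j_1,\ldots,j_k}[g_1]_{i_1j_1}\cdots[g_k]_{i_kj_k}Y_{j_1\ldots j_k},\qquad g\in G\coloneqq \mathrm{GL}_n(\CC)^k,
\end{align*}
and two tensors are called isomorphic when they are related in this way. Isomorphism of matrices is decided by their ranks. At order three the problem is already at least as hard as graph isomorphism, and is polynomial-time equivalent to the isomorphism problems for algebras and cubic forms \cite{GQ,GQT}. It also arises in the classification of entangled quantum states \cite{DVC} and, over finite fields, as a hardness assumption in cryptography \cite{JQSY}.

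In this work we ask whether hard instances survive a small random perturbation. This is the question of smoothed analysis \cite{ST}, which has recently been answered for graph isomorphism \cite{AKM}. It is more demanding than an average-case analysis. A tensor with independent, centered entries is well-conditioned because of concentration of measure, whereas a slight perturbation of an adversarial tensor can lie exponentially close to the most degenerate tensors in $\cT$.

Our setting is the following. The order $k\geq3$ is fixed and $n>k$. The modes are partitioned into blocks, and $V\subset\cT$ is the space of tensors that are unchanged when modes in the same block are permuted. Singleton blocks give $V=\cT$, while a single block gives the homogeneous polynomials of degree $k$ in $n$ variables. A tensor in $V$ is determined by $N=\dim V$ free entries, whose real and imaginary parts identify $V$ with $\RR^{2N}$. For $0<\sigma\leq1$, a random $Y\in V$ is called \emph{$\sigma$-smooth} if
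\begin{align}
\label{eqn:smooth}
Y\text{ has a density on }\RR^{2N}\text{ bounded by }\sigma^{-2N},\qquad E\Vert Y\Vert^2\leq3n^k,
\end{align}
where $\Vert Y\Vert$ is the Frobenius norm. The main example starts from any $Y^0\in V$ with entries of modulus at most one, and adds independent $N(0,\sigma^2)$ noise to each of the $2N$ coordinates. Algorithms receive \emph{rational} tensors, meaning dense arrays over $\mathbb{Q}(i)$, and running times count bit operations. We write $\poly(x,y,\ldots)$ for a positive quantity that is at most $(2+x+y+\cdots)^c$, where $c$ depends only on $k$ and can change between occurrences. Our central result, Theorem \ref{thm:main}, is that with probability $1-\delta$ a $\sigma$-smooth tensor, recorded to $\poly(n,\log\sigma^{-1},\log\delta^{-1})$ bits, can be tested for isomorphism against every rational tensor in polynomial time.

The closest earlier work is that of Chizewer et al.\ \cite{CEMQ}, who give average-case algorithms for isomorphism under orthogonal and unitary changes of basis. Their smoothed results require noise of order at least $\Vert Y^0\Vert^2$. They pose smoothed analysis for these groups as their Open Problem 2, and average-case orbit closure intersection as Open Problem 3. For the general linear group they list even the average case as open. We treat the exact decision versions of these problems, with noise that can be exponentially small. Over finite fields the known average-case algorithms for three-tensors and cubic forms take exponential time \cite{GQT,LLQTW}, and in characteristic zero efficient equivalence tests are available for special polynomials such as sums of powers \cite{Kayal,KS}. The strategy of first minimizing the norm over an orbit and then testing unitary equivalence is not ours. It underlies the normal form of \cite{VDD}, and was made into a polynomial-time algorithm for matrix tuples in \cite{AGLOW}. For tensors, norm minimization is understood for centered Gaussian arrays \cite{FORW}, but in the worst case it faces exponential barriers \cite{FR,CNW}. A smoothed analysis of the related problem of frame scaling appears in \cite{KLLR}.

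Section \ref{sec:balanced} reviews balanced tensors, the minimizers of the norm. Two kinds of covariants are constructed in Section \ref{sec:covariants}. The first kind is easy to compute and aligns two balanced tensors, while the second is used only in the analysis and controls how far a tensor is from being balanced. In Section \ref{sec:algorithm} these are combined into an exact isomorphism test whose running time depends on the logarithm of a condition number. Section \ref{sec:remez} shows that any two balanced tensors are, up to a unitary change of basis, joined by a great circle of balanced tensors, and deduces a Remez inequality. This inequality is used in Section \ref{sec:smoothed} to bound the condition number of a perturbed tensor. All proofs are in the Appendix.

\section{Geometry of Balanced Tensors}
\label{sec:balanced}

Equip $\cT$ with the inner product $\langle Y,Z\rangle=\sum_I\overline{Y_I}Z_I$. For matrices, $\Vert\cdot\Vert$ is the operator norm and $\Vert\cdot\Vert_F$ is the Frobenius norm. Two subgroups of $G$ that will be needed are $G_1=\mathrm{SL}_n(\CC)^k$ and $K=\mathrm{U}(n)^k$. The space $\pp$ consists of the $k$-tuples $X$ of traceless Hermitian matrices, with norm $\vert X\vert=(k\sum_a\Vert X_a\Vert_F^2)^{1/2}$. Such a tuple acts on $\cT$ by
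\begin{align*}
X\cdot Y=\sum_{a=1}^k(I\otimes\cdots\otimes X_a\otimes\cdots\otimes I)Y.
\end{align*}
This operator is Hermitian, has norm at most $\vert X\vert$, and its exponential is the action of $e^X=(e^{X_1},\ldots,e^{X_k})\in G_1$.

Let $\rho_a(Y)$ be the partial trace of $YY^*$ over every mode but $a$, and let $\rho_{aa'}(Y)$ be the partial trace over every mode but $a$ and $a'$. A non-zero tensor is \emph{balanced} if each $\rho_a(Y)$ is a multiple of the identity, or equivalently if
\begin{align}
\label{eqn:balanced}
\langle Y,X\cdot Y\rangle=0\quad\text{for all }X\in\pp.
\end{align}
These are the likelihood equations of a Kronecker covariance model, written in terms of the decorrelated observation \cite{AKRS,FORW}. Finding a $g$ that balances $Y$ is known as tensor scaling.

The theorem of Kempf and Ness \cite{KN} states that a tensor is balanced if and only if it minimizes the norm over its $G_1$-orbit, and that the balanced tensors in a $G_1$-orbit, if there are any, form one orbit of $\mathrm{SU}(n)^k$. Consequently, the balanced tensors of unit norm in $GY$ form at most one $K$-orbit. When they exist we let $Z(Y)$ denote any one of them.

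\subsection{Balanced Tensors with Symmetries}

Let $G_V$, $K_V$ and $\pp_V$ consist of the tuples in $G$, $K$ and $\pp$ whose components agree within each block. All of these preserve $V$. If $Y\in V$ then the partial traces $\rho_a(Y)$ also agree within each block, so it is enough to check \eqref{eqn:balanced} for $X\in\pp_V$. The set of balanced tensors of unit norm in $V$ is denoted by $\cZ$.

\section{Covariants for Balanced Tensors}
\label{sec:covariants}

\subsection{The Partial Trace Covariants}

The algorithms of \cite{CEMQ} align two tensors using the eigenvectors of the matrices $\rho_a$. After balancing, these matrices carry no information, and so we pass to partial traces of higher degree. Take $a'=a+1$ modulo $k$, and view $\rho_{aa'}$ as an operator on $\CC^n\otimes\CC^n$ with mode $a$ as the first factor. Let $\Gamma$ denote transposition of the second factor, and let $\tr_1$ denote the partial trace that retains the first. Define
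\begin{align*}
C_a(Z)=\tr_1\big((\rho_{aa'}(Z)^\Gamma)^3\big),\qquad D_a(Z)=\tr_1\big((I\otimes C_{a'}(Z))\rho_{aa'}(Z)\big).
\end{align*}
When $k=3$, the trace of $C_a$ is Kempe's invariant \cite{Kempe}. The equivariance and cyclic permutation properties of the partial trace \cite[Lemmas 0.2, 0.3]{MH} give $C_a(UZ)=U_aC_a(Z)U_a^*$ and $D_a(UZ)=U_aD_a(Z)U_a^*$ for $U\in K$. Hence if $Z'=UZ$, the matrix $U_a$ is in the kernel of the linear map
\begin{align*}
\cL_a^{Z,Z'}(A)=\big(C_a(Z')A-AC_a(Z),\;D_a(Z')A-AD_a(Z)\big),
\end{align*}
and in fact
\begin{align}
\label{eqn:intertwine}
\cL_a^{Z,Z'}(U_aA)=U_a\cL_a^{Z,Z}(A).
\end{align}
The kernel is spanned by $U_a$ exactly when $\cL_a^{Z,Z}$ is injective on traceless matrices.

\begin{definition}
The gap $\gamma(Z)$ is the smallest singular value of any of the maps $\cL_1^{Z,Z},\ldots,\cL_k^{Z,Z}$ restricted to traceless matrices. The product of the squares of all of these singular values is $P(Z)$.
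\end{definition}

Both $\gamma$ and $P$ are $K$-invariant. Being a product of Gram determinants, $P$ is a polynomial in the real and imaginary parts of $Z$, of degree at most $d\coloneqq16kn^2$. The entire analysis requires only one tensor with a sizeable gap:

\begin{lemma}
\label{lem:witness}
There is a real, balanced tensor $W$ of unit norm that is symmetric in all $k$ modes and has $\gamma(W)\geq1/\poly(n)$.
\end{lemma}

The tensor $W$ is a perturbation of the Fermat form $\sum_ix_i^k$, and it lies in every one of the spaces $V$. No balancing is needed for compact groups, where Lemma \ref{lem:witness} immediately gives a smoothed result for real or complex noise of any size.

\begin{corollary}
\label{cor:compact}
Unitary isomorphism of rational tensors $Y,Y'$, and orthogonal isomorphism when both are real, can be decided in polynomial time whenever $P(Y)\neq0$. If the coordinates of a random real or complex $Y\in V$ are independent and none takes any one value with probability above $p$, then $\Pr(P(Y)=0)\leq dp$.
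\end{corollary}

\subsection{Covariants of Polynomial Degree}

Under the general linear group, we also have to bound the change of basis that balances a tensor and the bit length of an isomorphism. Both bounds come from the next result. Let $\Ad(g_a)$ be the $n^2\times n^2$ matrix of the map $A\mapsto g_aAg_a^{-1}$.

\begin{theorem}
\label{thm:frames}
There are an integer $m=\poly(n)$ and polynomial maps $F_1,\ldots,F_k:\cT\rightarrow\CC^{n^2\times n^2}$, homogeneous of degree $m$ and with integer coefficients, such that
\begin{align}
\label{eqn:frames}
F_a(gY)=\Ad(g_a)F_a(Y)\quad\text{for all }g\in G_1,\qquad\Vert F_a(Y)\Vert\leq e^{\poly(n)}\Vert Y\Vert^m,
\end{align}
and such that $\Delta\coloneqq\prod_a\det F_a$ does not vanish at $W$.
\end{theorem}

The polynomial $\Delta$ is $G_1$-invariant, has degree $\nu\coloneqq kn^2m$, and is not identically zero on $V$. We make no claim that it can be evaluated efficiently, and the algorithm never evaluates it. Theorem \ref{thm:frames} contrasts with the exponential degrees needed to generate all invariants of tuples of tensors or cubic forms \cite{DM}. Its proof applies Laplace's method to an integral over the unitary group, a device used in \cite{FW} to study the minimal norm of an orbit. Lemma \ref{lem:witness} is what makes the method effective at a polynomial degree.

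\begin{lemma}
\label{lem:growth}
Let $Y\in V$ have $\Vert Y\Vert=1$ and $\vert\Delta(Y)\vert\geq e^{-Q}$, where $Q\geq1$. The following hold with $B=\exp\poly(n,Q)$.
\begin{enumerate}
\item[(i)] For all $g\in G_1$ and all $a$, $\max(\Vert g_a\Vert,\Vert g_a^{-1}\Vert)\leq B\Vert gY\Vert^m$.
\item[(ii)] The orbit $G_1Y$ is closed. For some $g^\circ\in G_1\cap G_V$ the tensor $g^\circ Y$ is balanced, and $B^{-1}\leq\Vert g^\circ Y\Vert\leq1$.
\item[(iii)] For all $X\in\pp$, $\Vert X\cdot Z(Y)\Vert\geq\vert X\vert/B$.
\item[(iv)] If $g\in G$ and $gY$ is a multiple of $Y$, then every $g_a$ is a scalar matrix.
\end{enumerate}
\end{lemma}

\section{An Exact Test for Well-Conditioned Tensors}
\label{sec:algorithm}

If $Y$ has Gaussian integer entries and $\Delta(Y)\neq0$, then $\vert\Delta(Y)\vert\geq1$. Lemma \ref{lem:growth} thus confines the minimizer of the norm to a ball of polynomial radius. Within such a ball the trust-region Newton method of \cite{AGLOW,BFGOWW} converges quickly. We include a proof that accounts for rounding.

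\begin{theorem}
\label{thm:scaling}
There is an algorithm that takes an integer $b$ and a rational tensor $Y$ of bit length $L$ with $\Delta(Y)\neq0$, and runs in time $\poly(L,b)$. It returns rational matrices within $2^{-b}$ of the components of some $g\in G$ for which $gY$ is balanced, $\Vert gY\Vert=1$, and $\Vert g_a\Vert,\Vert g_a^{-1}\Vert\leq\exp\poly(L)$.
\end{theorem}

This is a worst-case statement on the complement of a hypersurface of degree $\poly(n)$. The exponential diameters found in \cite{FR} therefore do not occur on this complement.

\begin{definition}
The condition number of $Y$ is $\kappa(Y)=1/\gamma(Z(Y))$ if $\Delta(Y)\neq0$, and $\kappa(Y)=\infty$ otherwise.
\end{definition}

The isomorphism test for rational tensors $Y$ and $Y'$ has four steps.
\begin{enumerate}
\item Approximate $g,g'\in G$ for which $Z=gY$ and $Z'=g'Y'$ are balanced and have unit norm.
\item For each mode $a$, approximate a non-zero matrix $A_a$ in the kernel of $\cL_a^{Z,Z'}$.
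\item Divide $(g_a')^{-1}A_ag_a$ by an entry of largest modulus, and round the result to a rational matrix $\bar h_a$ using continued fractions.
\item Check in exact arithmetic that every $\bar h_a$ is invertible and that $Y'$ is a non-zero multiple of $\bar hY$. If so, return the resulting isomorphism.
\end{enumerate}
The answer is ``no'' if any step fails or exceeds its allotted time.

\begin{theorem}
\label{thm:test}
Given an integer $Q\geq1$ and rational tensors $Y,Y'$ of total bit length $L$, the test can be run deterministically in time $\poly(L,Q)$. Anything it returns other than ``no'' is a rational $h\in G$ with $hY=Y'$. If $\kappa(Y)\leq e^Q$ and the tensors are isomorphic, it returns such an $h$.
\end{theorem}

Nothing is assumed about $Y'$. The last two steps avoid the need for a lower bound on the distance between distinct orbits, since Theorem \ref{thm:frames} shows that an isomorphism, if there is one, has a short rational description.

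\section{A Remez Inequality on the Set of Balanced Tensors}
\label{sec:remez}

It remains to show that $P(Z(Y))$ is rarely small. Standard anti-concentration inequalities do not apply, because $Z(Y)$ is not a polynomial in $Y$. It is defined by roughly $kn^2$ equations, for which B\'ezout's theorem gives only an exponential bound on the degree. This would allow $P(Z(Y))$ to vanish to exponential order near the tensor chosen by the adversary. The following theorem rules this out.

\begin{theorem}
\label{thm:remez}
For any $Z,Z''\in\cZ$ there is a $U\in K_V$ such that
\begin{align*}
\cos(t)Z+\sin(t)UZ''\in\cZ\quad\text{for all }t\in\RR.
\end{align*}
If $f$ is a $K_V$-invariant real polynomial on $V$ of degree at most $j$, then for every $Z\in\cZ$ and $0<r\leq1$
\begin{align}
\label{eqn:remez}
\max_{Z'\in\cZ:\;\Vert Z'-Z\Vert\leq r}\vert f(Z')\vert\geq\Big(\frac r8\Big)^{2j}\max_{\cZ}\vert f\vert.
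\end{align}
\end{theorem}

Neither the dimension nor the number of equations defining $\cZ$ appears in \eqref{eqn:remez}, and $Z$ is allowed to be a singular point. The proof chooses $U$ so that all of the cross terms in \eqref{eqn:balanced} vanish at once. For the circle group this is the choice of phase in the usual proof of the Toeplitz--Hausdorff theorem. Taking $f=P$, inequality \eqref{eqn:remez} carries the gap of the single tensor $W$ into every neighbourhood of every balanced tensor.

\section{Smoothed Analysis: Exponentially Small Noise Suffices}
\label{sec:smoothed}

The function $P(Z(Y))$ is analytic, and by Theorem \ref{thm:remez} it behaves on small balls like a polynomial of degree $2d$. This yields a bound on the volume of the ill-conditioned tensors that is stable under rounding.

\begin{theorem}
\label{thm:volume}
For every $t\geq1$ there are $Q=\poly(n,t)$ and a set $\mathcal{E}\subset V$ of Lebesgue measure at most $e^{-t}$ with the following property. If $Y\in V\setminus\mathcal{E}$ and $\Vert Y\Vert\leq e^t$, then $\kappa(\tilde Y)\leq e^Q$ for all $\tilde Y\in V$ with $\Vert\tilde Y-Y\Vert\leq e^{-Q}$.
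\end{theorem}

Combining Theorems \ref{thm:test} and \ref{thm:volume} gives the main result:

\begin{theorem}
\label{thm:main}
For $\sigma,\delta\in(0,1]$ there is an integer $Q=\poly(n,\log\sigma^{-1},\log\delta^{-1})$ such that every $\sigma$-smooth $Y\in V$ has the following property with probability at least $1-\delta$. For every rational $\tilde Y\in V$ with $\Vert\tilde Y-Y\Vert\leq e^{-Q}$ and every rational $Y'\in\cT$, the test with parameter $Q$ correctly decides whether $\tilde Y$ and $Y'$ are isomorphic, and finds an isomorphism if there is one. The running time is $\poly(L,\log\sigma^{-1},\log\delta^{-1})$, where $L$ is the bit length of $(\tilde Y,Y')$.
\end{theorem}

In particular, the running time remains polynomial when both $\sigma$ and $\delta$ equal $2^{-n}$. The tensor $Y'$ may be chosen after the noise has been seen. On the exceptional event the test can overlook an isomorphism, but it never reports a false one. The average case of Gaussian tensors corresponds to $Y^0=0$.

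By Lemma \ref{lem:growth} the matrices in an isomorphism are unique up to scale. Problems that ask for an isomorphism of a special form can therefore be solved by inspecting the output.

\begin{corollary}
\label{cor:applications}
On the event of Theorem \ref{thm:main}, and within the same running time, it can be decided for every rational $Y'$ whether
\begin{enumerate}
\item[(i)] $Y'\in G_V\tilde Y$. For a single block, this is the equivalence of homogeneous polynomials of degree $k$ under a linear change of variables.
\item[(ii)] the closures of $G_1\tilde Y$ and $G_1Y'$ intersect.
\item[(iii)] $\tilde Y$ and $Y'$ are the structure constants of isomorphic algebras over $\CC$, when $k=3$.
\end{enumerate}
\end{corollary}

In the worst case, orbit closure intersection for tensors is at least as hard as graph isomorphism \cite{LW}, as are the other two problems \cite{GQ,GQT}.

\section{Conclusion}

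We have shown that tensor isomorphism, polynomial equivalence and orbit closure intersection over $\CC$ can be solved in polynomial time after an exponentially small perturbation. The exponents are large and no attempt was made to reduce them. Two extensions are not settled by our arguments.

The first concerns the noise. The unperturbed tensor may be real, but Theorem \ref{thm:main} requires noise that is complex and is recorded to polynomially many bits. Corollary \ref{cor:compact} and Theorems \ref{thm:scaling} and \ref{thm:test} have no such restriction. The obstacle to real noise is Theorem \ref{thm:remez}, whose proof uses that multiplication by $i$ turns Hermitian matrices into generators of the compact group. A real counterpart of \eqref{eqn:remez}, with exponent polynomial in $n$, would remove it.

The second concerns other representations, such as tensors with unequal side lengths or alternating forms. The proof of Theorem \ref{thm:remez} applies to any unitary representation of a compact group that contains the scalars. What is needed in each new case is an analogue of Lemma \ref{lem:witness}, namely one balanced vector whose covariants have an inverse polynomial gap.

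\begin{thebibliography}{99}

\bibitem{AGLOW} Z.~Allen-Zhu, A.~Garg, Y.~Li, R.~Oliveira, and A.~Wigderson. Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. In \emph{STOC}, 2018.

\bibitem{AKRS} C.~Am\'endola, K.~Kohn, P.~Reichenbach, and A.~Seigal. Invariant theory and scaling algorithms for maximum likelihood estimation. \emph{SIAM J. Appl. Algebra Geom.}, 5, 2021.

\bibitem{AKM} M.~Anastos, M.~Kwan, and B.~Moore. Smoothed analysis for graph isomorphism. In \emph{STOC}, 2025.

\bibitem{BG} Yu.~A. Brudnyi and M.~I. Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izv.}, 7, 1973.

\bibitem{BFGOWW} P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter, and A.~Wigderson. Towards a theory of non-commutative optimization. In \emph{FOCS}, 2019.

\bibitem{CEMQ} J.~Chizewer, S.~Everett, D.~Mithal, and Y.~Qiao. Random tensor isomorphism under orthogonal and unitary actions. arXiv:2603.27128, 2026.

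\bibitem{CNW} C.~Criscitiello, H.~Nieuwboer, and M.~Walter. Negative curvature obstructs the existence of good barriers for interior-point methods. arXiv:2604.07319, 2026.

\bibitem{DM} H.~Derksen and V.~Makam. An exponential lower bound for the degrees of invariants of cubic forms and tensor actions. \emph{Adv. Math.}, 368, 2020.

\bibitem{DVC} W.~D\"ur, G.~Vidal, and J.~I. Cirac. Three qubits can be entangled in two inequivalent ways. \emph{Phys. Rev. A}, 62, 2000.

\bibitem{FORW} C.~Franks, R.~Oliveira, A.~Ramachandran, and M.~Walter. Near optimal sample complexity for matrix and tensor normal models via geodesic convexity. arXiv:2110.07583, 2021.

\bibitem{FR} C.~Franks and P.~Reichenbach. Barriers for recent methods in geodesic optimization. In \emph{CCC}, 2021.

\bibitem{FW} C.~Franks and M.~Walter. Minimal length in an orbit closure as a semiclassical limit. arXiv:2004.14872, 2020.

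\bibitem{GQ} J.~A. Grochow and Y.~Qiao. On the complexity of isomorphism problems for tensors, groups, and polynomials I: tensor isomorphism-completeness. \emph{SIAM J. Comput.}, 52, 2023.

\bibitem{GQT} J.~A. Grochow, Y.~Qiao, and G.~Tang. Average-case algorithms for testing isomorphism of polynomials, algebras, and multilinear forms. arXiv:2012.01085, 2020.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{JQSY} Z.~Ji, Y.~Qiao, F.~Song, and A.~Yun. General linear group action on tensors: a candidate for post-quantum cryptography. In \emph{TCC}, 2019.

\bibitem{Kayal} N.~Kayal. Efficient algorithms for some special cases of the polynomial equivalence problem. In \emph{SODA}, 2011.

\bibitem{Kempe} J.~Kempe. Multiparticle entanglement and its applications to cryptography. \emph{Phys. Rev. A}, 60, 1999.

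\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732. Springer, 1979.

\bibitem{KS} P.~Koiran and M.~Skomra. Derandomization and absolute reconstruction for sums of powers of linear forms. arXiv:1912.02021, 2019.

\bibitem{KLLR} T.~C. Kwok, L.~C. Lau, Y.~T. Lee, and A.~Ramachandran. The Paulsen problem, continuous operator scaling, and smoothed analysis. In \emph{STOC}, 2018.

\bibitem{LLQTW} T.~Li, Y.~Li, Y.~Qiao, D.~Tao, and Y.~Wang. On the average-case complexity landscape for Tensor-Isomorphism-complete problems over finite fields. arXiv:2604.00591, 2026.

\bibitem{LW} V.~Lysikov and M.~Walter. Complexity theory of orbit closure intersection for tensors: reductions, completeness, and graph isomorphism hardness. arXiv:2411.04639, 2024.

\bibitem{MH} A.~McCormack and P.~Hoff. Information geometry and asymptotics for Kronecker covariances. arXiv:2308.02260, 2023.

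\bibitem{ST} D.~A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM}, 51, 2004.

\bibitem{VDD} F.~Verstraete, J.~Dehaene, and B.~De Moor. Normal forms and entanglement measures for multipartite quantum states. \emph{Phys. Rev. A}, 68, 2003.

\bibitem{Weyl} H.~Weyl. \emph{The Classical Groups}. Princeton University Press, 1946.

\end{thebibliography}

\newpage
\appendix
\section{Proofs}

\begin{auxlemma}
\label{lem:basic}
If $\Vert Z\Vert,\Vert Z'\Vert\leq1$, then
\begin{align*}
\Vert C_a(Z)-C_a(Z')\Vert_F\leq6\Vert Z-Z'\Vert,\qquad\Vert D_a(Z)-D_a(Z')\Vert_F\leq8\Vert Z-Z'\Vert,
\end{align*}
and $\min(1,\gamma(Z))^{2kn^2}\leq P(Z)\leq9^{kn^2}\gamma(Z)^2$.
\end{auxlemma}
\begin{proof}
Partial traces do not increase the trace norm, and $\Gamma$ preserves the Frobenius norm. The trace norm of a product of three matrices is at most the product of their Frobenius norms. Thus $C_a$ and $D_a$ are the diagonal values of real-multilinear maps in six and eight arguments, each of norm at most one with respect to the trace norm. Changing one argument at a time gives the Lipschitz bounds. It also follows that $\Vert\cL_a^{Z,Z}\Vert\leq2\sqrt2<3$, so $P(Z)$ is the product of $k(n^2-1)$ numbers in $[\gamma(Z)^2,9]$, one of which is $\gamma(Z)^2$.
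\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:witness}}]
In this proof $O(\epsilon^j)$ denotes a term of norm at most $\epsilon^j\poly(n)$. Let $J=\sum_ie_i^{\otimes k}$. Let $S$ be the symmetric tensor with $S_{i_1\ldots i_k}=i_1i_2\cdots i_k$ when the indices are distinct, and with all other entries zero. Put $M=\rho_1(S)$, and let $\Lambda=\diag(M)$ be its diagonal part. For $i\neq j$,
\begin{align*}
M_{ij}=(k-1)!\,ij\,s_{ij},\qquad M_{ii}-M_{jj}=(k-1)!\,(i^2-j^2)s_{ij},\qquad s_{ij}=\sum_{A}\prod_{l\in A}l^2,
\end{align*}
where $A$ ranges over the subsets of $\{1,\ldots,n\}\setminus\{i,j\}$ of size $k-1$. As $n>k$, we have $s_{ij}\geq1$. So $M$ is an integer matrix of norm $\poly(n)$, with distinct diagonal entries and non-zero off-diagonal entries.

For a real symmetric matrix $X$, define the symmetric tensors $T=(X,\ldots,X)\cdot J$ and $w=J+\epsilon S+T$. Because $k\geq3$, we have $S_{ih\ldots h}=0$ for all $i,h$, while $T_{ih\ldots h}=X_{ih}$ for $i\neq h$ and $T_{h\ldots h}=kX_{hh}$. Therefore
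\begin{align*}
\rho_1(w)=I+\epsilon^2M+\mathcal{A}(X)+\epsilon\ell(X)+q(X).
\end{align*}
Here $\mathcal{A}$ multiplies off-diagonal entries by $2$ and diagonal entries by $2k$, and $\ell$ and $q$ are a linear and a quadratic map of norm $\poly(n)$. For $\epsilon\leq1/\poly(n)$, the map $X\mapsto-\mathcal{A}^{-1}(\epsilon^2M+\epsilon\ell(X)+q(X))$ is a contraction of the ball $\Vert X\Vert_F\leq\epsilon^2\Vert M\Vert_F$. Take $X$ to be its fixed point. Then $\rho_a(w)=I$ for all $a$ by symmetry, and
\begin{align}
\label{eqn:fixedpoint}
X=-\epsilon^2\mathcal{A}^{-1}(M)+O(\epsilon^3).
\end{align}

We next expand the covariants of $w$, which do not depend on $a$. Let $\Pi$ be the orthogonal projection onto the span of the vectors $e_h\otimes e_h$, so that $\rho_{12}(J)=\rho_{12}(J)^\Gamma=\Pi$. Write $\rho_{12}(w)^\Gamma=\Pi+R$, where $R=O(\epsilon)$ is symmetric. With $l$ ranging over the remaining $k-2$ indices,
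\begin{align*}
[\Pi+R]_{ij,hh}=\sum_lw_{ihl}w_{hjl}.
\end{align*}
The term of first order in $\epsilon$ is $\epsilon(\delta_{ih}S_{hjh\ldots h}+\delta_{jh}S_{ih\ldots h})=0$. Hence $R\Pi=O(\epsilon^2)$, and
\begin{align*}
(\Pi+R)^3=\Pi+R\Pi+\Pi R+\Pi R\Pi+O(\epsilon^3).
\end{align*}
Since $S_{hhl}=0$,
\begin{align*}
[\tr_1(R\Pi)]_{ih}=R_{ih,hh}=\sum_lw_{ihl}w_{hhl}-\delta_{ih}=T_{ih\ldots h}+\delta_{ih}T_{h\ldots h}+O(\epsilon^3).
\end{align*}
By \eqref{eqn:fixedpoint}, $\tr_1(R\Pi)=-\tfrac12\epsilon^2(M+\Lambda)+O(\epsilon^3)$. The matrix $\tr_1(\Pi R)$ is the transpose of this, and $\tr_1(\Pi R\Pi)$ is its diagonal part. Summing these terms, and then using $\tr_1((I\otimes A)\Pi)=\diag(A)$, gives
\begin{align*}
C_a(w)=I-\epsilon^2(M+2\Lambda)+O(\epsilon^3),\qquad D_a(w)=I-3\epsilon^2\Lambda+O(\epsilon^3).
\end{align*}

Let $A$ be traceless, with diagonal part $A'$ and off-diagonal part $A''$. The properties of $M$ imply
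\begin{align*}
\Vert[\Lambda,A]\Vert_F\geq\Vert A''\Vert_F,\qquad\Vert[M,A']\Vert_F^2\geq\sum_{i\neq j}\vert A_{ii}-A_{jj}\vert^2=2n\Vert A'\Vert_F^2.
\end{align*}
Together these give $\Vert A\Vert_F\leq\poly(n)\big(\Vert[M+2\Lambda,A]\Vert_F+\Vert[\Lambda,A]\Vert_F\big)$. It follows that $\gamma(w)\geq\epsilon^2/\poly(n)-\epsilon^3\poly(n)$, which is at least $1/\poly(n)$ for a suitable $\epsilon=n^{-c}$. Passing to $W=w/\sqrt n$ divides $C_a$ by $n^3$ and $D_a$ by $n^4$, which completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:compact}}]
If $P(Y)\neq0$ and $Y'=UY$ with $U\in K$, then by \eqref{eqn:intertwine} the kernel of $\cL_a^{Y,Y'}$ is spanned by $U_a$. Compute these kernels by exact linear algebra. Accept if each is spanned by a matrix $A_a$ with $A_a^*A_a$ scalar, $Y'$ is a multiple of $AY$, and $\Vert Y'\Vert=\Vert Y\Vert$. These conditions are necessary, and they are sufficient since the $A_a$ can then be rescaled to a unitary isomorphism. For real tensors the $A_a$ and the scale factors can be taken real. As $W\in V$ is real and $P(W)\neq0$, the polynomial $P$ vanishes identically neither on $V$ nor on its real tensors. The probability bound is then the Schwartz--Zippel lemma.
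\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:frames}}]
For a multiple $m\geq1000$ of $n$, define
\begin{align*}
\Phi_a(Y)=\int\langle UW,Y\rangle^m\Ad(U_a)\,dU,
\end{align*}
where $dU$ is the Haar probability measure on $\mathrm{SU}(n)^k$. This is a homogeneous polynomial of degree $m$ in $Y$. It satisfies $\Phi_a(gY)=\Ad(g_a)\Phi_a(Y)$ for $g\in\mathrm{SU}(n)^k$, and hence for $g\in G_1$ by Zariski density. We first show that $\Phi_a(W)$ is invertible for some $m=\poly(n)$.

Put $\chi(U)=\langle UW,W\rangle$, and let $\beta_a$ be the Frobenius distance from $U_a$ to the scalar matrices. Some unit multiple of $UW$ is at distance $\sqrt{2(1-\vert\chi(U)\vert)}$ from $W$. The covariants of this tensor are those of $W$ conjugated by $U_a$, so Lemma \ref{lem:basic} gives
\begin{align}
\label{eqn:rigid}
\gamma(W)\beta_a\leq\Vert\cL_a^{W,W}(U_a)\Vert_F\leq10\sqrt{2(1-\vert\chi(U)\vert)}.
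\end{align}
The eigenvalues of $U_a$ are within $2\beta_a$ of each other, so their arguments can be chosen within $\pi\beta_a$ of the first one. Subtracting the mean argument, we obtain $U_a=\zeta_ae^{iX_a}$ with $X_a$ traceless Hermitian, $\Vert X_a\Vert_F\leq\pi\sqrt n\beta_a$ and $\zeta_a^n=1$. Let $r(U)$ be the least value of $\vert X\vert$ over all representations with $X\in\pp$ and $\zeta_a^n=1$. Then $r(U)\leq k\pi\sqrt n\max_a\beta_a$. By \eqref{eqn:rigid} and Lemma \ref{lem:witness},
\begin{align}
\label{eqn:decay}
\vert\chi(U)\vert\leq1-\eta\,r(U)^2\quad\text{for some }\eta\geq1/\poly(n).
\end{align}

As $n$ divides $m$, the factors $\zeta_a$ do not affect the integrand, and we may take $U=e^{iX}$ with $\vert X\vert=r=r(U)$. By the spectral theorem $\chi(U)=Ee^{-i\omega}$ for a real random variable with $\vert\omega\vert\leq r$. Its mean is $\langle W,X\cdot W\rangle=0$ because $W$ is balanced. Hence $\operatorname{Re}\chi\geq1-r^2/2$ and $\vert\operatorname{Im}\chi\vert\leq r^3/6$. There are three ranges to consider.
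\begin{itemize}
\item If $r\leq m^{-1/3}$, then $\vert\arg\chi^m\vert\leq1/3$ and $\Vert\Ad(U_a)-I\Vert\leq2r\leq1/5$. The Hermitian part of $\chi^m\Ad(U_a)$ is then at least $\tfrac12\vert\chi\vert^mI$.
\item If moreover $r\leq m^{-1/2}$, then $\vert\chi\vert^m\geq1/2$.
\item If $r>m^{-1/3}$, the integrand has norm at most $\exp(-\eta m^{1/3})$ by \eqref{eqn:decay}.
\end{itemize}
The second range contains every $U$ with $\Vert U_a-I\Vert_F\leq\tau\coloneqq(k\pi\sqrt{nm})^{-1}$ for all $a$. The group $\mathrm{SU}(n)$ lies in a ball of radius $\sqrt n$ in $\RR^{2n^2}$, and so is covered by $(3\sqrt n/\tau)^{2n^2}$ translates of $\{\Vert U_a-I\Vert_F\leq\tau\}$. The Hermitian part of $\Phi_a(W)$ therefore has smallest eigenvalue at least
\begin{align*}
\tfrac14\big(3k\pi n\sqrt m\big)^{-2kn^2}-\exp(-\eta m^{1/3}),
\end{align*}
which is positive for some $m=\poly(n)$.

The columns of $\Phi_a$ belong to the space $\mathcal{F}_a$ of homogeneous polynomial maps $f:\cT\rightarrow\CC^{n\times n}$ of degree $m$ with $f(gY)=g_af(Y)g_a^{-1}$ for $g\in G_1$. Thus the values $f(W)$, $f\in\mathcal{F}_a$, span $\CC^{n\times n}$. Every such $f$ has the form $f(Y)=H(Y^{\otimes m})$, where $H$ is an equivariant linear map. The space of these $H$ is the tensor product, over the modes, of spaces of $\mathrm{SL}_n$-invariant mixed tensors. The first fundamental theorem \cite{Weyl} states that the latter are spanned by products of Kronecker deltas and Levi-Civita symbols in disjoint sets of indices. So $\mathcal{F}_a$ is spanned by maps for which $H$ is an $n^2\times n^{km}$ matrix with entries in $\{0,\pm1\}$. These have integer coefficients and satisfy $\Vert f(Y)\Vert_F\leq n^{1+km/2}\Vert Y\Vert^m$. Choose $n^2$ of them whose values at $W$ are linearly independent, and let these be the columns of $F_a$.
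\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:growth}}]
The bound in \eqref{eqn:frames} shows that $\vert\det F_a(Y)\vert\geq e^{-Q-\poly(n)}$, and then Cramer's rule gives $\Vert F_a(Y)^{-1}\Vert\leq\exp\poly(n,Q)$. For $g\in G_1$,
\begin{align*}
\Vert g_a\Vert\Vert g_a^{-1}\Vert=\Vert\Ad(g_a)\Vert\leq\Vert F_a(gY)\Vert\Vert F_a(Y)^{-1}\Vert\leq B\Vert gY\Vert^m.
\end{align*}
Both factors on the left are at least one since $\det g_a=1$. This proves (i), and also shows $\Vert gY\Vert\geq B^{-1/m}$.

By (i), the map $g\mapsto gY$ is proper on $G_1$. The orbit is therefore closed, and $\Vert gY\Vert$ attains its minimum over $G_1\cap G_V$ at some $g^\circ$. The first-order conditions are \eqref{eqn:balanced} for $X\in\pp_V$, so $g^\circ Y$ is balanced. This proves (ii).

For (iii), note that $Z=Z(Y)$ is in the $K$-orbit of $g^\circ Y/\Vert g^\circ Y\Vert$. Hence $\vert\Delta(Z)\vert\geq\vert\Delta(Y)\vert$ and $\Vert F_a(Z)^{-1}\Vert\leq\exp\poly(n,Q)$. Differentiating $F_a(e^{tX}Z)=\Ad(e^{tX_a})F_a(Z)$ at $t=0$ gives
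\begin{align*}
\operatorname{ad}(X_a)=dF_a(Z)[X\cdot Z]\,F_a(Z)^{-1}.
\end{align*}
Cauchy's estimate and \eqref{eqn:frames} bound the norm of $dF_a(Z)$ by $e^{\poly(n)}$. As $X_a$ is traceless Hermitian, $\Vert\operatorname{ad}(X_a)\Vert\geq\Vert X_a\Vert$, and (iii) follows.

In (iv), equation \eqref{eqn:frames} and homogeneity show that $\Ad(g_a)F_a(Y)$ is a multiple of the invertible matrix $F_a(Y)$. So $\Ad(g_a)$ is scalar. It fixes $I$, and is therefore the identity, which means that $g_a$ is scalar.
\end{proof}

\begin{auxlemma}
\label{lem:model}
For $v\in\cT$ put $q_v(X)=2\langle v,X\cdot v\rangle+6\Vert X\cdot v\Vert^2$. If $X\in\pp$ and $\vert X\vert\leq1/2$, then
\begin{align*}
9q_v(X/9)\leq\Vert e^Xv\Vert^2-\Vert v\Vert^2\leq q_v(X).
\end{align*}
\end{auxlemma}
\begin{proof}
The function $h(t)=\Vert e^{tX}v\Vert^2$ has the form $\sum_jc_je^{2t\omega_j}$, with $c_j\geq0$ and $\vert\omega_j\vert\leq1/2$. Thus $e^{-1}h''(0)\leq h''(t)\leq eh''(0)$ on $[0,1]$. We have $h'(0)=2\langle v,X\cdot v\rangle$ and $h''(0)=4\Vert X\cdot v\Vert^2$. By Taylor's formula, $h(1)-h(0)-h'(0)$ is between $\tfrac23\Vert X\cdot v\Vert^2$ and $6\Vert X\cdot v\Vert^2$, which is the claim.
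\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:scaling}}]
After clearing denominators $\vert\Delta(Y)\vert\geq1$, so Lemma \ref{lem:growth} applies to $Y/\Vert Y\Vert$ with $V=\cT$ and $Q=\poly(L)$. Let $\phi(g)=\Vert gY\Vert^2$ on $G_1$, with minimum $\phi^\circ=\phi(g^\circ)$. On the set $\mathcal{S}=\{\phi\leq2\phi(I)\}$ all $\Vert g_a^{\pm1}\Vert$ are at most $\exp\poly(L)$. For $g\in\mathcal{S}$, the polar decomposition of $g^\circ g^{-1}$ therefore provides $H\in\pp$ with $\phi(e^Hg)=\phi^\circ$ and $\vert H\vert\leq R$, where $1\leq R=\poly(L)$. Apply Lemma \ref{lem:model} to $H/(2R)$, and use the convexity of $t\mapsto\phi(e^{tH}g)$, to get
\begin{align*}
\min_{\vert X\vert\leq1/2}q_{gY}(X)\leq\frac{\phi(e^{H/(2R)}g)-\phi(g)}{9}\leq-\frac{\phi(g)-\phi^\circ}{18R}.
\end{align*}

Fix a tolerance $0<\tau\leq\phi(I)/(36R)$ and start from $g^{(0)}=I$. Given a rational $g^{(j)}\in\mathcal{S}$, find a rational $X$ with $\vert X\vert\leq1/2$ at which $q_{g^{(j)}Y}$ is within $\tau$ of this minimum. This is the minimization of a convex quadratic over an ellipsoid, which takes time polynomial in the input length and $\log\tau^{-1}$ \cite{GLS}. Round the components of $e^Xg^{(j)}$ to $\poly(L,\log\tau^{-1})$ bits and divide the first row of each by its determinant. As $\phi$ has Lipschitz constant $\exp\poly(L)$ near $e^Xg^{(j)}$, this gives a rational $g^{(j+1)}\in G_1$ with $\phi(g^{(j+1)})\leq\phi(e^Xg^{(j)})+\tau$. Its bit length does not grow with $j$. By Lemma \ref{lem:model} and induction,
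\begin{align*}
\phi(g^{(j)})-\phi^\circ\leq\Big(1-\frac1{18R}\Big)^j(\phi(I)-\phi^\circ)+36R\tau,
\end{align*}
and in particular the iterates remain in $\mathcal{S}$. So for any $b'$ we obtain $\hat g\in\mathcal{S}$ with $\phi(\hat g)-\phi^\circ\leq2^{-b'}$ in time $\poly(L,b')$.

Write $\hat g=Ue^Xg^\circ$ with $U\in\mathrm{SU}(n)^k$ and $X\in\pp$. The tensor $g^\circ Y$ is balanced, so Lemma \ref{lem:model} and parts (ii) and (iii) of Lemma \ref{lem:growth} give
\begin{align*}
\phi(\hat g)-\phi^\circ\geq e^{-\poly(L)}\min(\vert X\vert,1/2)^2,
\end{align*}
where the case $\vert X\vert>1/2$ follows by convexity. For large $b'=\poly(L,b)$, the components of $\hat g$ are thus within $2^{-b'/2}e^{\poly(L)}$ of those of $Ug^\circ$. It remains to multiply the first component by a rational approximation of $\Vert\hat gY\Vert^{-1}$ and by the denominator that was cleared.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:test}}]
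The time limit and the exact check in step 4 give the first two claims. Suppose that $\kappa(Y)\leq e^Q$ and $Y'=hY$ for some $h\in G$. Rescaling, we may assume that both tensors have Gaussian integer entries.

Write $hY=c\tilde hY$, with $c\neq0$ and $\tilde h\in G_1$ having components proportional to those of $h$. By \eqref{eqn:frames}, $\Delta(Y')\neq0$ and
\begin{align*}
F_a(Y')\operatorname{adj}F_a(Y)=c^m\det F_a(Y)\,\Ad(h_a).
\end{align*}
The left side is a Gaussian integer matrix whose entries have modulus at most $H=\exp\poly(L)$. The entries of $\Ad(h_a)$ are the products $[h_a]_{ij}[h_a^{-1}]_{pq}$. Fixing a non-zero entry of $h_a^{-1}$, we see that every ratio of two entries of $h_a$ is a ratio of two such Gaussian integers. Its real and imaginary parts have denominators at most $H^2$, and so continued fractions recover them from approximations with error below $1/(2H^4)$. It is enough to show that steps 1--3 achieve this accuracy in time $\poly(L,Q)$.

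Theorem \ref{thm:scaling} applies to both tensors and approximates $g$, $g'$, $Z$ and $Z'$ to any $b$ bits in time $\poly(L,b)$. By the Kempf--Ness theorem $Z'=UZ$ for some $U\in K$. By Lemma \ref{lem:growth}(iv), $(g_a')^{-1}U_ag_a$ is a multiple of $h_a$. Equation \eqref{eqn:intertwine} shows that $\cL=\cL_a^{Z,Z'}$ has kernel $\CC U_a$, and that its other singular values are at least $\gamma(Z)\geq e^{-Q}$.

For a small rational $\tau>0$, compute a rational $\hat\cL$ with $\Vert\hat\cL^*\hat\cL-\cL^*\cL\Vert\leq\tau^2$. The matrix $\tau(\tau I+\hat\cL^*\hat\cL)^{-1}$ is then within $\tau'=\tau(1+e^{2Q})$ of the orthogonal projection onto $\CC U_a$. This projection has a column of norm at least $1/n$. So if $\tau'\leq1/(4n)$, a longest column of the computed matrix is within $\tau'$ of a multiple $A_a$ of $U_a$ with $\Vert A_a\Vert_F\geq1/(2n)$. The matrix $(g_a')^{-1}A_ag_a$ is a multiple of $h_a$ with norm at least $e^{-\poly(L)}$, and it is computed with error at most $(\tau'+2^{-b})e^{\poly(L)}$. Division by the largest computed entry increases the error by a further factor of at most $e^{\poly(L)}$. Taking $b$ and $\log\tau^{-1}$ to be $\poly(L,Q)$ gives the required accuracy. Each $\bar h_a$ is then a non-zero multiple of $h_a$, and step 4 succeeds.
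\end{proof}

The next lemma is a standard consequence of the inequality of Brudnyi and Ganzburg \cite{BG}.

\begin{auxlemma}
\label{lem:BG}
Let $\Omega\subset\RR^p$ be a convex body, let $E\subset\Omega$ have positive measure, and let $f$ be a real polynomial of degree at most $j$. Then
\begin{align*}
\sup_\Omega\vert f\vert\leq\Big(\frac{4p\vol(\Omega)}{\vol(E)}\Big)^j\sup_E\vert f\vert.
\end{align*}
\end{auxlemma}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:remez}}]
Choose $U$ to maximize $\operatorname{Im}\langle Z,UZ''\rangle$ over the compact group $K_V$, and put $Z^\dagger=UZ''\in\cZ$. Let $\qq$ be the space of Hermitian operators on $V$ spanned by $\pp_V$ and the identity. For $X\in\qq$, the operators $e^{isX}$ come from $K_V$, so
\begin{align*}
0=\frac{d}{ds}\bigg\vert_{s=0}\operatorname{Im}\langle Z,e^{isX}Z^\dagger\rangle=\operatorname{Re}\langle Z,XZ^\dagger\rangle.
\end{align*}
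Consequently $Z_t=\cos(t)Z+\sin(t)Z^\dagger$ satisfies
\begin{align*}
\langle Z_t,XZ_t\rangle=\cos^2(t)\langle Z,XZ\rangle+\sin^2(t)\langle Z^\dagger,XZ^\dagger\rangle.
\end{align*}
Taking $X$ to be the identity shows $\Vert Z_t\Vert=1$, and taking $X\in\pp_V$ shows that $Z_t$ is balanced.

For \eqref{eqn:remez}, let $Z''$ maximize $\vert f\vert$ over $\cZ$. The function $\tilde f(x)=(1+x^2)^jf(Z_{2\arctan x})$ is a polynomial of degree at most $2j$, and $\tilde f(1)=2^jf(Z'')$ by invariance. Lemma \ref{lem:BG} with $\Omega=[0,1]$ and $E=[0,r/2]$ provides an $x\in E$ with $\vert\tilde f(x)\vert\geq(r/8)^{2j}2^j\vert f(Z'')\vert$. As $(1+x^2)^j\leq2^j$ and $\Vert Z_{2\arctan x}-Z\Vert\leq2x\leq r$, the result follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:volume}}]
Call a positive number \emph{moderate} if its logarithm has absolute value at most $\poly(n,t)$. Every moderate number below is independent of $Y$. Balls in $V\cong\RR^{2N}$ are taken in the Frobenius norm, which is extended to a Hermitian norm on the complexification $\CC^{2N}$. Where $\Delta(Y)\neq0$, define the $G$-invariant function $\psi(Y)=P(Z(Y))\geq0$.

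\emph{Step 1: removing the tensors where $\Delta$ is small.} As a function of the free entries, $\Delta$ is a non-zero polynomial with integer coefficients. The mean of $\vert\Delta\vert^2$ over the unit torus is thus at least one. The cube $\Omega=[-e^t,e^t]^{2N}$ contains this torus, so Lemma \ref{lem:BG} applied to $\vert\Delta\vert^2$ gives
\begin{align*}
\vol\{Y\in\Omega:\vert\Delta(Y)\vert<\alpha\}\leq8N\vol(\Omega)\,\alpha^{1/\nu}.
\end{align*}
Fix a moderate $\alpha$ for which the right side is at most $e^{-t}/2$, and let
\begin{align*}
\Omega_1=\{Y\in V:\Vert Y\Vert\leq e^t,\;\vert\Delta(Y)\vert\geq\alpha\}.
\end{align*}
By \eqref{eqn:frames}, the norms of the tensors in $\Omega_1$ lie between two moderate numbers. Lemma \ref{lem:growth} then supplies a moderate $B\geq1$ with the following property. For each $Y\in\Omega_1$ there is a $g\in G_V$ such that $Z=gY\in\cZ$, the operators $g$ and $g^{-1}$ on $V$ have norm at most $B$, and $\Vert X\cdot Z\Vert\geq\vert X\vert/B$ for $X\in\pp$.

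\emph{Step 2: analytic continuation.} We claim that there are moderate $r_0\leq1$ and $B_1$ such that, for each $Y\in\Omega_1$, the function $\xi\mapsto\psi(Y+\xi)$ is defined for real $\Vert\xi\Vert\leq r_0$ and has a holomorphic extension to $\{\xi\in\CC^{2N}:\Vert\xi\Vert<r_0\}$ that is bounded by $B_1$.

Let $X_0$ be the identity on $V$, and let $X_1,\ldots,X_p$ be an orthonormal basis of $\pp_V$. For $\xi\in V$ and $x\in\RR^{p+1}$ put
\begin{align*}
v(\xi,x)=\exp\Big(\sum_jx_jX_j\Big)(Z+\xi),\qquad\Psi_j(\xi,x)=\langle v(\xi,x),X_jv(\xi,x)\rangle-\delta_{j0}.
\end{align*}
Then $v(\xi,x)$ is in the $G$-orbit of $Z+\xi$, and it lies in $\cZ$ exactly when $\Psi(\xi,x)=0$. The real coordinates of $v$ are entire functions of $(\xi,x)$. The polynomial $P$ has degree at most $d$ and coefficients at most $e^{\poly(n)}$. Hence $\Psi$ and $P\circ v$ extend to entire functions that are bounded by $e^{\poly(n)}$ for $\Vert\xi\Vert,\Vert x\Vert\leq1$.

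We have $\Psi(0,0)=0$, and $A=\partial_x\Psi(0,0)$ has entries $2\operatorname{Re}\langle X_iZ,X_jZ\rangle$. Since $Z$ is orthogonal to $X_1Z,\ldots,X_pZ$, Step 1 gives $\Vert A^{-1}\Vert\leq B^2$. By Cauchy's estimates there is a moderate $B_2\geq1$ such that, for $\Vert\xi\Vert,\Vert x\Vert\leq1/4$,
\begin{align*}
\Vert\Psi(\xi,0)\Vert\leq B_2\Vert\xi\Vert,\qquad\Vert\partial_x\Psi(\xi,x)-A\Vert\leq B_2(\Vert\xi\Vert+\Vert x\Vert).
\end{align*}
Set $r_1=1/(4B^2B_2)$. For complex $\xi$ with $\Vert\xi\Vert\leq2r_1^2$, the map $x\mapsto x-A^{-1}\Psi(\xi,x)$ sends the ball $\Vert x\Vert\leq r_1$ to itself with Lipschitz constant $1/2$. Its iterates from $x=0$ converge uniformly to a zero $x(\xi)$ of $\Psi(\xi,\cdot)$, which is holomorphic in $\xi$ and real for real $\xi$.

The gradient of $\Delta$ is bounded by a moderate number within distance one of $\Omega_1$. We can therefore choose a moderate $r_0\leq2r_1^2/B$ so that $\Delta(Y+\xi)\neq0$ for real $\Vert\xi\Vert\leq r_0$. For such $\xi$,
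\begin{align*}
\psi(Y+\xi)=\psi(Z+g\xi)=P\big(v(g\xi,x(g\xi))\big),
\end{align*}
and the right side is the required extension.

\emph{Step 3: a lower bound on every ball.} Let $Y\in\Omega_1$ and $0<r\leq r_0$. By Theorem \ref{thm:remez} there is a $Z'\in\cZ$ with $\Vert Z'-Z\Vert\leq r/B$ and $P(Z')\geq(r/8B)^{2d}P(W)$. The tensor $g^{-1}Z'$ is within $r$ of $Y$, and $\psi(g^{-1}Z')=P(Z')$. Lemmas \ref{lem:witness} and \ref{lem:basic} give $P(W)\geq e^{-\poly(n)}$. So for a moderate $c$,
\begin{align}
\label{eqn:local}
\sup_{\xi\in V:\;\Vert\xi\Vert\leq r}\psi(Y+\xi)\geq cr^{2d}.
\end{align}

\emph{Step 4: the volume of the sublevel set.} Let $\psi_0$ be the Taylor polynomial of degree $2d$ of $\psi$ at $Y\in\Omega_1$. For $r\leq r_0/2$, Cauchy's estimates along complex lines show that $\vert\psi-\psi_0\vert\leq B_3r^{2d+1}$ on the real ball $\mathcal{B}$ of radius $r$ about $Y$, where $B_3=2B_1r_0^{-2d-1}$. Define the moderate numbers
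\begin{align*}
\theta=\tfrac12e^{-t}(8e^t)^{-2N},\qquad\beta=\frac c4\Big(\frac{\theta}{8N}\Big)^{2d},\qquad r=\min\Big(\frac{r_0}2,\frac\beta{B_3}\Big).
\end{align*}
By \eqref{eqn:local}, $\sup_{\mathcal{B}}\vert\psi_0\vert\geq\tfrac34cr^{2d}$. On the set $E=\{Y''\in\mathcal{B}:\psi(Y'')\leq\beta r^{2d}\}$ we have $\vert\psi_0\vert\leq2\beta r^{2d}$. If $E$ has positive measure, Lemma \ref{lem:BG} gives
\begin{align*}
\frac{3c}4\leq2\beta\Big(\frac{8N\vol(\mathcal{B})}{\vol(E)}\Big)^{2d}=\frac c2\Big(\frac{\theta\vol(\mathcal{B})}{\vol(E)}\Big)^{2d}.
\end{align*}
Thus $\vol(E)\leq\theta\vol(\mathcal{B})$ in all cases.

Cover $\Omega_1$ by the balls of radius $r$ centered at the points of a maximal $r$-separated subset. The concentric balls of radius $r/2$ are disjoint and lie in $[-2e^t,2e^t]^{2N}$, so the covering balls have total volume at most $(8e^t)^{2N}$. The set of $Y\in\Omega_1$ with $\psi(Y)\leq\beta r^{2d}$ therefore has measure at most $e^{-t}/2$. Let $\mathcal{E}$ be its union with the set removed in Step 1.

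If $Y\notin\mathcal{E}$ and $\Vert Y\Vert\leq e^t$, then $Y\in\Omega_1$ and $\psi(Y)>\beta r^{2d}$. By Step 2 and Cauchy's estimates, $\psi$ has a moderate Lipschitz constant on the ball of radius $r_0/2$ about $Y$. Hence $\Delta(\tilde Y)\neq0$ and $\psi(\tilde Y)\geq\beta r^{2d}/2$ for all $\tilde Y\in V$ within some moderate distance of $Y$. Lemma \ref{lem:basic} gives $\kappa(\tilde Y)^2\leq9^{kn^2}/\psi(\tilde Y)$, which completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Apply Theorem \ref{thm:volume} with $t=2N\log\sigma^{-1}+\log(6n^k/\delta)$, and round $Q$ up to an integer. By \eqref{eqn:smooth} and Markov's inequality,
\begin{align*}
\Pr(Y\in\mathcal{E})\leq\sigma^{-2N}e^{-t}\leq\delta/2,\qquad\Pr(\Vert Y\Vert>e^t)\leq3n^ke^{-2t}\leq\delta/2.
\end{align*}
Outside of these two events $\kappa(\tilde Y)\leq e^Q$ for every $\tilde Y$ in the statement, and Theorem \ref{thm:test} applies.
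\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:applications}}]
On the event in question $\Delta(\tilde Y)\neq0$. If the closures in (ii) intersect then $\Delta(Y')=\Delta(\tilde Y)$, so both orbits are closed by Lemma \ref{lem:growth}(ii), and they coincide. In all three problems a positive answer thus requires an isomorphism, and we may assume that the test has found $h$ with $h\tilde Y=Y'$. By Lemma \ref{lem:growth}(iv), every other isomorphism is $(t_1h_1,\ldots,t_kh_k)$ with $\prod_at_a=1$.

In (i) it is necessary that $Y'\in V$, and this is also sufficient. Exchanging two components of $h$ in the same block gives another isomorphism, so these components are proportional. Hence $Y'$ is a multiple of $g\tilde Y$ for some $g\in G_V$. The multiple is absorbed by rescaling the matrix of one block by a suitable root.

In (ii) the orbits coincide if and only if $\prod_a\det h_a=1$. This product is unchanged by the rescalings above. When it equals one, choosing $t_a^n=1/\det h_a$ for $a<k$ and $t_k=\prod_{a<k}t_a^{-1}$ gives an isomorphism in $G_1$.

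In (iii), an algebra isomorphism is a tensor isomorphism of the form $(g,g,g^{-\top})$. Replacing $g$ by $sg$ multiplies the image of $\tilde Y$ by $s$. So one exists if and only if $h_1$, $h_2$ and $h_3^{-\top}$ are proportional.
\end{proof}

\end{document}
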